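\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\sE{\mathsf{E}}
\def\ind{\mathbf{1}}
\def\eps{\varepsilon}
\def\vf{\varphi}
\def\bF{\overline F}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}
\allowdisplaybreaks[1]

\begin{document}

\title[Fluctuation exponents without solvability]{Fluctuation exponents for
directed polymers without exact solvability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A one-dimensional directed polymer of length $n$ at inverse temperature
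$\beta_0n^{-\alpha}$ is predicted to have exponents
$\chi=\frac13(1-4\alpha)$ and $\zeta=\frac23(1-\alpha)$. We prove this for two
models with no known exact solution or explicit invariant measure. For the
Gaussian walk in a smooth Gaussian environment we cover the whole range
$0\le\alpha\le1/4$. In particular $\chi=1/3$ and $\zeta=2/3$ at every fixed
temperature. For the lattice polymer with general i.i.d.\ weights we cover
$1/16<\alpha\le1/4$. When $\alpha>0$ the upper and lower bounds match up to
constants.
\end{abstract}

\maketitle

\section{Main results}

\subsection{Introduction}
A directed polymer is a random walk of length $n$ reweighted by $e^{\beta H}$,
where $H$ is the sum of a random environment along the path. Write $n^\chi$ for
the size of the fluctuations of the free energy and $n^\zeta$ for those of the
path. In $1+1$ dimensions, with $\beta=\beta_0n^{-\alpha}$, Alberts, Khanin and
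Quastel \cite{AKQ0} conjectured that
\be\label{conj}
\chi(\alpha)=\tfrac13(1-4\alpha),\qquad \zeta(\alpha)=\tfrac23(1-\alpha),
\qquad 0\le\alpha\le\tfrac14,
\ee
regardless of the details of the model. The case $\alpha=0$ is the
Kardar-Parisi-Zhang (KPZ) prediction.

Moreno Flores, Sepp\"al\"ainen and Valk\'o \cite{MSV} proved \eqref{conj} for
the stationary O'Connell-Yor polymer. For its point-to-point version they found
$\chi$ when $\alpha<1/4$ and bounded $\zeta$ from above, with tails
$b^{-3/2}$ and $b^{-3}$. At fixed temperature, tails of the correct order were
later obtained in \cite{LS}. These proofs rest on the explicit stationary
structure of that model.

Less is known for other models. The lattice polymer has a scaling limit at
$\alpha=1/4$ \cite{AKQ}. For $\alpha<1/4$, Krishnan and Quastel \cite{KQ}
proved Tracy-Widom fluctuations for weights that match enough moments of the
log-gamma weights. Ransford \cite{Ra} treated general weights for
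$1/5<\alpha<1/4$, and conjectured that his comparison extends to
$\alpha>2/17$. For the Gaussian walk in a Gaussian environment at fixed
temperature, Mejane \cite{Me} proved $\zeta\le3/4$, and Petermann \cite{Pe}
proved $\zeta\ge3/5$ for an exponential covariance. In the related setting of
rotationally invariant first-passage percolation, the variance was recently
bounded by $n^{1-\eps}$ \cite{AB,BSS}.

This paper removes solvability from the results of \cite{MSV} in two standard
models. (The O'Connell-Yor polymer is not a special case of either.)
\begin{enumerate}
\item[(i)] For the point-to-point Gaussian polymer we prove \eqref{conj} for
all $0\le\alpha\le1/4$, including the lower bound for the path. The tails are
of the form $e^{-cb^{3/2}}$ and $e^{-cb^3}$. For $\alpha>0$ the bounds hold
with constants, and for $\alpha=0$ with factors $e^{O((\log\log n)^2)}$.
\item[(ii)] For the point-to-line lattice polymer with any weights having an
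exponential moment, we prove \eqref{conj} up to constants for
$1/16<\alpha\le1/4$.
\item[(iii)] For the same lattice polymer we prove the predicted inequality
$2\chi\le\zeta-2\alpha$ for all $0<\alpha\le1/4$.
\end{enumerate}

The values \eqref{conj} solve the equations $\chi=2\zeta-1$ and
$2\chi=\zeta-2\alpha$. The inequality $\chi\ge2\zeta-1$ follows from curvature
by a known argument \cite{Me,NP}. The second equation is normally derived from
a Brownian invariant measure. We derive it by comparing the derivative of the
covariance of the free energy with the probability that two polymers meet.

The closest earlier work on this point is that of Gu and Quastel \cite{GQ}.
They combined Gaussian integration by parts with the exchangeability of two
polymers after they meet, and deduced the invariance of Brownian motion for the
KPZ equation. Both ideas in Lemma \ref{ibp} below are theirs. Exact relations
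between covariance and coalescence have since been obtained for the
O'Connell-Yor polymer \cite{RSZZ} and the directed landscape \cite{GQX}. We
show that such a relation survives as a two-sided inequality when the model is
not solvable, and that this determines the exponents. On the lattice there is
neither a Gaussian structure nor a continuous translation, and we replace
integration by parts with an exact area formula (Lemma \ref{area}).

The lattice case $0\le\alpha\le1/16$ remains open. For $\alpha>0$ the only
missing ingredient is the curvature estimate \eqref{curv2}. We prove no limit
laws.

\vspace{2ex}
\noindent\textsc{Organization of the paper.} Sections \ref{s-g} and \ref{s-l}
state the results, and Sections \ref{pf-g} and \ref{pf-l} prove them. Section
\ref{facts} contains two estimates on bridges.

\vspace{2ex}
\noindent\textsc{Notation and conventions.} The symbols $\P$, $\E$ and
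$\|\cdot\|_p$ refer to the environment, and $\overline X=X-\E X$. Quenched path
measures are denoted by $Q$ and averaged ones by $P=\E Q$, with expectation
$E$. Expectation over a reference path is $\sE$. Constants $c,C$ may change
from line to line. The predicted scales of the free energy and of the path are
\be\label{scales}
\sigma=(\beta^4n)^{1/3},\quad R=(\beta n)^{2/3},\qquad\text{so that}\quad
R^2=n\sigma,\quad \sigma^2=\beta^2R,\quad \sigma R=\beta^2n .
\ee
For length $\tau n$ and $\beta=\beta_0n^{-\alpha}$ they are multiples of
$\tau^{1/3}n^{\chi(\alpha)}$ and $\tau^{2/3}n^{\zeta(\alpha)}$. We always
assume $\sigma\ge\sigma_0$ for a large constant $\sigma_0$. This corresponds to
the condition $\tau\ge\tau_0$ in \cite{MSV}, and it forces $n$ to be large.

\subsection{The Gaussian polymer}\label{s-g}
Let $\xi_1,\xi_2,\dots$ be independent centered stationary Gaussian processes
on $\bR$ with covariance $\rho$. Assume that $\rho$ is smooth, nonincreasing on
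$[0,\infty)$ and supported in $[-r_0,r_0]$, with $\rho(0)=1$. Let $X$ be a
standard Brownian bridge on $[0,n]$ from $0$ to $0$, so that $(X_k)$ is a pinned
Gaussian walk. The free energy and the polymer measure are
\[
F=\log\sE\, e^{\beta H(X)},\qquad Q(A)=\sE[e^{\beta H(X)-F};A],\qquad
H(X)=\sum_{k=1}^{n-1}\xi_k(X_k).
\]
Fix any $\beta_0<\infty$ and let $0<\beta\le\beta_0$. The letter $K$ stands for
a quantity of the form
\[ K=C\exp\{C(\beta\log\log n)^2\},\qquad C=C(\rho,\beta_0). \]
Thus $K=n^{o(1)}$ always. It is bounded if $\beta\le1/\log\log n$, and in
particular if $\alpha>0$.

\begin{theorem}\label{t-free}
If $\sigma\ge\sigma_0(\rho,\beta_0)$, then
\be\label{free1}
K^{-1}\sigma\le\E|\bF|\le(\Var F)^{1/2}\le K\sigma ,
\ee
and for all $b\ge1$,
\be\label{free2}
\P\{|\bF|\ge b\sigma\}\le C\exp\{-K^{-1}\min(b^{3/2},b\sigma)\}.
\ee
\end{theorem}

\begin{theorem}\label{t-path}
Fix $0<\gamma<1/2$, on which the constants may also depend. If
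$\sigma\ge\sigma_0$ and $\gamma n\le m\le(1-\gamma)n$ is an integer, then
\begin{align}
P\{|X_m|\ge bR\}&\le C\exp\{-K^{-1}\min(b^3,b^2\sigma)\},&&b\ge1,\label{path1}\\
\sup_{a\in\bR}P\{|X_m-a|\le\delta R\}&\le K\delta^{2/3},&&n^{-1}\le\delta\le1.
\label{path2}
\end{align}
Consequently $K^{-1}R\le E|X_m|\le KR$.
\end{theorem}

\subsection{The lattice polymer}\label{s-l}
Let $\omega(k,x)$ be i.i.d.\ with mean $0$ and variance $1$, and assume
$\E e^{c|\omega|}<\infty$ for some $c>0$. For simple symmetric random walk $S$
started at $0$, put
\[ Z=\sE\exp\Bigl(\beta\sum_{k=1}^n\omega(k,S_k)\Bigr). \]
As before, $E$ is expectation under the averaged polymer measure. In the next
two theorems $\eps>0$ is fixed, and $C,\sigma_0$ depend on $\eps$ and on the law
of $\omega$.

\begin{theorem}\label{t-lat}
If $\sigma\ge\sigma_0$ and $\beta\le n^{-1/16-\eps}$, then
\[
C^{-1}\sigma\le\E\bigl|\,\overline{\log Z}\,\bigr|\le(\Var\log Z)^{1/2}\le C\sigma
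\qquad\text{and}\qquad C^{-1}R\le E|S_n|\le CR .
\]
\end{theorem}

\begin{theorem}\label{t-rel}
If $\sigma\ge\sigma_0$ and $\beta\le n^{-\eps}$, then
$\Var\log Z\le C\beta^2(1+E|S_n|)$.
\end{theorem}

\section{Proofs for the Gaussian polymer}\label{pf-g}

\subsection{Preliminaries}
For $v\in\bR^{n-1}$ let $F(v)=\log\sE\,e^{\beta H(X+v)}$, and write
$\partial_k=\partial/\partial v_k$. Each $\xi_k$ can be translated separately,
so $F(v)$ has the law of $F$. Write $F_{x,y}$ for $F(v)$ when
$v_k=x+(y-x)k/n$, and $Q_{x,y}$ for the polymer measure on paths from $x$ to
$y$. Under $\E Q_{x,y}$ the path minus this linear function has law $P$.

The variable $\max_k\sup_z(|\xi_k(z)|+|\xi_k'(z)|)/(1+|z|)$ has Gaussian tails.
A polynomial in it bounds $F(v)$ and $\nabla F(v)$ locally uniformly in $v$,
and Jensen's inequality bounds $e^{-F(v)}$ by a lognormal variable. This
justifies the differentiations below.

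For $x>0$ and $y\ge0$, let $\la\cdot\ra$ denote expectation or probability for
a pair $(X,X')$ with law $Q_{0,0}\otimes Q_{x,y}$. Let $Y=X'-X$. Let $T$ and
$T'$ be the first and last zeros of $Y$, with $T=\infty$ and $T'=-\infty$ if
there is none. Call $\vf\in C^1(\bR)$ \emph{admissible} if $\vf'$ is positive
and of polynomial growth, and $\log\vf'$ is $1$-Lipschitz. For such $\vf$
define a finite measure on pairs of paths by
\[ \mu(\cdot)=\E\bigl[\vf'(\bF)\la\cdot\ra\bigr]. \]

\begin{lemma}\label{ibp}
For $1\le k<n$,
\[
-\E[\partial_kF_{x,y}\,\vf(\bF)]
=\beta^2\mu\bigl(|\rho'(Y_k)|;\ k<T\text{ or }k>T'\bigr).
\]
\end{lemma}

\begin{proof}
We have $\partial_kF_{x,y}=\beta\sE[\xi_k'(X_k')e^{\beta H(X')-F_{x,y}}]$ and
$\E\xi_k'(z)\xi_k(z')=\rho'(z-z')$. Integrate $\xi_k'(X'_k)$ by parts for a
fixed path $X'$. The factor $e^{\beta H(X')}$ contributes $\rho'(0)=0$. The
factor $e^{-F_{x,y}}$ contributes the mean of $\rho'(X_k'-X_k'')$ for two
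independent samples from $Q_{x,y}$, which vanishes since $\rho'$ is odd. The
factor $\vf(\bF)$ contributes $\beta^2\mu(\rho'(Y_k))$.

Exchanging the two paths on $[T,T']$ preserves $\la\cdot\ra$ and changes the
sign of $Y$ there. So the event $T\le k\le T'$ contributes nothing. Off this
event $Y_k>0$, and hence $\rho'(Y_k)\le0$.
\end{proof}

\begin{lemma}\label{shear}
Let $s_k=k(n-k)/n$ and $r>0$. There is a deterministic $v$ with
\be\label{tilt}
Q\{\pm X_k\ge r\}\le\exp\{-r^2/(2s_k)+F(\pm v)-F\}.
\ee
For $x,y>0$,
\be\label{km}
\la T<\infty\ra=\exp\{-xy/n+F_{x,0}+F_{0,y}-F_{0,0}-F_{x,y}\}.
\ee
\end{lemma}

\begin{proof}
By the Cameron-Martin formula,
$E^Qe^{\theta X_k}=\exp\{\theta^2s_k/2+F(v)-F\}$ with
$v_j=\theta\,\sE X_jX_k$. Take $\theta=\pm r/s_k$ and use Markov's inequality.

Equation \eqref{km} is the Karlin-McGregor identity \cite{KM}. Exchanging the
paths after $T$ maps the pairs that meet onto all pairs that run from $0$ to
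$y$ and from $x$ to $0$, and preserves weights. The total weight of the paths
from $a$ to $b$ is $(2\pi n)^{-1/2}\exp\{-(b-a)^2/(2n)+F_{a,b}\}$.
\end{proof}

Since $s_k\le n/4$, inequality \eqref{tilt} implies
\be\label{pf}
P\{|X_k|\ge r\}\le2e^{-r^2/n}+4\,\P\{|\bF|\ge r^2/(2n)\}.
\ee

The next lemma compares the time two paths spend close together before they
meet with the probability that they meet. Its proof is in Section \ref{s-gap}.
Put $J=\lceil\log n\rceil$.

\begin{lemma}\label{gap}
Let $\vf$ be admissible and $J\le k\le n-J$. Then
\be\label{gapU}
\mu(T>k,\ Y_k\le r_0)\le K\mu(k<T\le k+1)+n^{-2}\mu(1).
\ee
The same holds with time reversed when $y>0$. If $y=0$, then
\be\label{gapL}
\mu(k<T\le k+1)\le K\mu\bigl(|\rho'(Y_k)|;\,T>k\bigr)+n^{-2}\mu(1).
\ee
The factor $K$ does not depend on $\vf,x,y,k$.
\end{lemma}

\subsection{Upper bounds}
Let $p\ge2$ and $N=\|\bF\|_p$. We claim that
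\be\label{mom} N\le p+Kp^{2/3}\sigma. \ee
We may assume $N\ge p$. The step from an integration by parts formula to
moment bounds is a standard one, see for example \cite{NV}. Take $\vf(0)=0$ and
$\vf'(t)=\max(p,|t|)^{p-2}$. This $\vf$ is admissible, and
$t\vf(t)\ge|t|^p/p$. Since $\E\max(p,|\bF|)^p\le2N^p$, H\"older's inequality
gives, for every event $A$,
\be\label{hold} \mu(A)\le2N^{p-2}\|\la A\ra\|_{p/2}. \ee

Write $\mu_r$ for $\mu$ when $x=y=r$. The environment is mixing under
translations, so $\E[\overline{F}_{r,r}\vf(\bF)]\to0$ as $r\to\infty$. Also
$\frac{d}{dr}F_{r,r}=\sum_k\partial_kF_{r,r}$. Lemma \ref{ibp} therefore yields
\be\label{start}
\frac{N^p}{p}\le\E[\bF\vf(\bF)]\le C\beta^2\int_0^\infty\sum_{k=1}^{n-1}
\mu_r\bigl(|Y_k|\le r_0;\ k<T\text{ or }k>T'\bigr)\,dr .
\ee

If $0\le q\le\min(1,e^{-u+V})$ with $u>0$ and $\|V\|_p\le4N$, then
\[ \|q\|_{p/2}\le e^{-u/2}+\P\{V>u/2\}^{2/p}\le C(N/u)^2. \]
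Apply this to \eqref{tilt} and \eqref{km}, in which the means of the free
energies cancel. The event $|Y_k|\le r_0$ forces $|X_k|$ or $|X_k'-r|$ to be at
least $(r-r_0)/2$. With \eqref{hold} we obtain
\begin{align}
\mu_r(T<\infty)&\le CN^{p-2}\min\{1,(nN)^2r^{-4}\},\label{b1}\\
\mu_r(|Y_k|\le r_0)&\le CN^{p-2}\min\{1,(s_kN)^2r^{-4}\}.\label{b2}
\end{align}
(For $r\le2r_0$ the second bound is trivial, because $s_kN\ge1$.)

Put $r_1=n\sqrt{nN}$ and split the integral in \eqref{start} into three parts.
By \eqref{b2}, the terms with $k<J$ or $k>n-J$ contribute at most
$CN^{p-2}J\sqrt{JN}$. Again by \eqref{b2}, the range $r>r_1$ contributes at most
$CN^{p-2}n^3N^2r_1^{-3}$. By \eqref{gapU}, its time reversal and \eqref{b1},
the rest contributes at most
\[
\int_0^{r_1}\bigl(2K\mu_r(T<\infty)+4n^{-1}N^{p-2}\bigr)\,dr\le KN^{p-2}\sqrt{nN}.
\]
The last bound dominates the other two. Hence $N^2\le Kp\beta^2\sqrt{nN}$,
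which gives \eqref{mom}.

The case $p=2$ is the upper bound in \eqref{free1}. Markov's inequality with
$p=\min(b^{3/2},b\sigma)/K$, for a large enough $K$, gives \eqref{free2}. (If
this $p$ is below $2$, then \eqref{free2} is trivial.) Finally \eqref{pf} with
$r=bR$ gives \eqref{path1}.

\subsection{Lower bounds}
\begin{proof}[Proof of \eqref{path2}]
Take $x=3\delta R/\gamma$ and $y=0$. Put $s=\delta^{-1/3}\sigma$, $\vf(0)=0$ and
$\vf'(t)=e^{-|t|/s}$. Then $\vf$ is admissible, $|\vf|\le s$ and $\mu(1)\le1$.
Define
\[ G(x)=\partial_yF_{x,y}\big|_{y=0}=\sum_k\frac kn\,\partial_kF_{x,0}. \]
The exponent in \eqref{km} is nonpositive. Dividing it by $y$ and letting
$y\downarrow0$ shows that
\[ G(x)-G(0)+x/n\ge0. \]
The law of $F_{x,y}$ does not depend on $y$. So this nonnegative variable has
mean $x/n$, and also $\E[G(0)\vf(\bF)]=0$. By Lemma \ref{ibp},
\[
\beta^2\sum_k\frac kn\,\mu\bigl(|\rho'(Y_k)|;\,T>k\bigr)=-\E[G(x)\vf(\bF)]
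\le\frac{2sx}n .
\]
By \eqref{scales}, $sx/(\beta^2n)=3\delta^{2/3}/\gamma$. Now \eqref{gapL} and
$\delta\ge1/n$ give
\be\label{mid} \sum_{k=m}^{n-J}\mu(k<T\le k+1)\le K\delta^{2/3}. \ee

It remains to treat the last $J$ steps. Let $k=n-J$. Exchanging the paths after
$T$ shows that $\E\la Y_k;T>k\ra=\E\la Y_k\ra=xJ/n\le C\delta$. Hence
$\mu(T>k,Y_k>r_0)\le C\delta$. By \eqref{gapU} and \eqref{mid},
$\mu(T>k,Y_k\le r_0)\le K\delta^{2/3}$. Altogether
$\mu(T>m)\le K\delta^{2/3}$. The upper bound in \eqref{free1} then gives
\[
\E\la T>m\ra\le e\,\mu(T>m)+\P\{|\bF|>s\}\le K\delta^{2/3}.
\]

On $\{T\le m\}$ the variables $X_m$ and $X'_m$ are exchangeable. So their
averaged distribution functions differ by at most $K\delta^{2/3}$. The averaged
law of $X_m'$ is that of $X_m$ translated by $x(1-m/n)\ge3\delta R$. Therefore
$P\{a<X_m\le a+3\delta R\}\le K\delta^{2/3}$ for all $a$.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{free1}]
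Take $m=\lfloor n/2\rfloor$ and $\delta=(2K)^{-3/2}$, with $K$ from
\eqref{path2}. By \eqref{path2} and \eqref{pf},
\[ \tfrac12\le2e^{-\delta^2\sigma}+4\,\P\{|\bF|\ge\delta^2\sigma/2\}. \]
If $\beta\le1/\log\log n$ then $K$ is bounded. Otherwise $\sigma\ge n^{1/4}$
and $K=n^{o(1)}$. In both cases $\delta^2\sigma\ge3$ once $\sigma_0$ is large,
and so $\E|\bF|\ge c\delta^2\sigma$.
\end{proof}

\subsection{The meeting estimates}\label{s-gap}
\begin{proof}[Proof of Lemma \ref{gap}]
Normalize $\mu$ to be a probability. With respect to two independent Brownian
bridges its density is proportional to
\[
\E\bigl[e^{\beta H(X)+\beta H(X')}\Psi(\xi)\bigr]
=\exp\Bigl\{\beta^2\sum_k(1+\rho(Y_k))\Bigr\}\,\E\Psi(\xi+g).
\]
Here $\Psi=\vf'(\bF)e^{-F-F_{x,y}}$ and
$g_k=\beta\rho(\cdot-X_k)+\beta\rho(\cdot-X'_k)$, and we used the Cameron-Martin
formula for $\xi$. This expression depends only on the unordered pairs
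$\{X_k,X_k'\}$. Changing one pair changes $g_k$ by at most $2\beta$, and so
changes each of $F$, $F_{x,y}$ and $\log\vf'(\bF)$ by at most $2\beta^2$.

For independent bridges $X+X'$ is independent of $Y$, and we integrate it out.
We conclude that under $\mu$ the process $Y$ is a Brownian bridge from $x$ to
$y$ of variance $2$, reweighted by a function of $|Y_1|,\dots,|Y_{n-1}|$. The
logarithm of this function changes by at most $7\beta^2$ when one argument is
changed. Only this description is used below, and it is symmetric under time
reversal.

By \eqref{chord} there is a constant $C_0$ such that, outside an event of
probability $n^{-2}/2$,
\be\label{kink}
\text{$Y$ stays within $C_0J$ of its chord over $[k-J,k+J]$.}
\ee
Put $M=C(1+\beta\log J)$ with $C$ large. Then $e^{CM^2}\le K$.

\smallskip
\emph{Proof of \eqref{gapU}.} Suppose that $T>k$, $Y_k\le r_0$ and
\eqref{kink} holds. Since $Y_{k-J}>0$, we have $Y_{k+J}\le CJ$. So it suffices
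to bound the probability of $\{T>k,\,Y_k\le r_0,\,Y_{k+J}\le CJ\}$.

On this event condition on $Y$ outside $(k,k+J)$. By \eqref{descent},
$Y_{k+1}\le M$ with conditional probability at least $1/2$. Given $Y$ outside
$(k,k+1)$, the path on that interval is an unweighted bridge. It hits zero with
probability $\exp(-Y_kY_{k+1}^+)\ge e^{-r_0M}$. This proves \eqref{gapU} with
$K=2e^{r_0M}$.

\smallskip
\emph{Proof of \eqref{gapL}.} Let $A=\{k<T\le k+1\}$. Since $y=0$, changing the
sign of $Y$ after $T$ preserves its law. On $A\cap\{Y_{k+J}\ge0\}$ the chord in
\eqref{kink} has height at least $Y_{k-J}/4$ at time $T$. Hence
\[
\mu(A,\,Y_{k-J}>4C_0J)=2\mu(A,\,Y_{k-J}>4C_0J,\,Y_{k+J}\ge0)\le n^{-2}.
\]
Next condition on $T$ and on $Y$ outside $(k-J,T)$. Without the weight,
$t\mapsto Y_{T-t}$ would be a three-dimensional Bessel bridge. This is the norm
of a Brownian bridge in $\bR^3$ from $0$ to $(Y_{k-J},0,0)$. Apply
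\eqref{descent} to the reweighted bridge in $\bR^3$ at time $T-k+2$, and then
use the sign change again. This gives
\be\label{red}
\mu(A)\le4\mu(A,\ Y_{k-2}\le M,\ Y_{k+2}\ge0)+n^{-2}.
\ee

Finally condition on $Y$ outside $(k-2,k+2)$, with $T>k-2$,
$Y_{k-2}=a\in(0,M]$ and $Y_{k+2}=b\ge0$. The conditional law is within a
constant factor of an unweighted bridge. Let
$g_t(z)=(4\pi t)^{-1/2}e^{-z^2/4t}$. For that bridge, $g_4(b-a)$ times the
probability of $A$ equals
\[
\int_2^3\frac at\,g_t(a)g_{4-t}(b)\,dt\le Ca\,e^{a^2/8}g_2(a)g_2(b).
\]
On the other hand, $g_4(b-a)$ times the mean of $|\rho'(Y_k)|\ind\{T>k\}$ equals
\begin{multline*}
\int_0^{r_0}|\rho'(z)|\bigl(g_2(a-z)-g_2(a+z)\bigr)g_2(b-z)\,dz\\
=g_2(a)g_2(b)\int_0^{r_0}2|\rho'(z)|\sinh(az/4)\,e^{(bz-z^2)/4}\,dz
\ge c\,a\,g_2(a)g_2(b).
\end{multline*}
The ratio of the two is at most $Ce^{M^2/8}$. Together with \eqref{red} this
proves \eqref{gapL}.
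\end{proof}

\section{Proofs for the lattice polymer}\label{pf-l}

\subsection{Preliminaries}
Throughout this section $n^{-1/4}\le\beta\le n^{-\eps}$ and
$|\theta|\le2\beta^2\log n$. Put $\delta=\eps/100$ and $J=\lceil n^\delta\rceil$.
Let $\ell$ be a power of $2$ within a factor $2$ of $\beta^{-4}n^{-\delta}$.

We use the coordinate $X_k=(S_k+k)/2$, whose steps $\eta_k$ lie in $\{0,1\}$.
For $1\le k\le n$ let $W_k(i)=e^{\beta\omega(k,2i-k)}/\E e^{\beta\omega}$, and
let $W_k\equiv1$ for other $k$. We allow the reference walk to step up with
probability $p=p(\theta)=e^\theta/(1+e^\theta)$, and put $q=1-p$. For sequences
indexed by $\bZ$ define
\[ \Pi V(i)=qV(i)+pV(i+1),\qquad \Pi^*V(i)=qV(i)+pV(i-1). \]
The point-to-line partition functions are given by $A_n=W_n$ and
$A_k=W_k\,\Pi A_{k+1}$. Write $h^\theta(x)=\log A_0(x)$ and
$h^\theta=h^\theta(0)$. Thus $h^0-\log Z$ is deterministic. The polymer started
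at the origin has quenched law $Q^\theta$ and averaged expectation $E^\theta$.
The following local estimates are proved in Section \ref{s-loc}.

\begin{lemma}\label{good}
For each $\theta$ there is an event $G^\theta$, of probability at least
$1-n^{-100}$, on which the following hold for $1\le k\le n$ and $|i|\le3n$.
\begin{enumerate}
\item[(a)] $|\log W_k(i)|\le\beta n^\delta$, and
$|A_k(i+1)/A_k(i)-1|\le C(\beta+|\psi_k(i)|)\le C\beta n^\delta$. Here
$\psi_k(i)$ is a function of $W_k,\dots,W_{k+J-1}$ with
$\E\psi_k(i)^2\le C\beta^2$.
\item[(b)] $|Q^\theta\{\eta_k=1\}-p|\le C\beta^2n^\delta$ if $k>\ell$.
\end{enumerate}
\end{lemma}

Off this event we use the bound $|\log A_k(i)|\le\Gamma$, where
$\Gamma=\sum_k\max_{|i|\le7n}|\log W_k(i)|$. It satisfies
$\|\Gamma\|_\nu\le C_\nu n$ for every $\nu$.

The next lemma replaces the shear invariance of the Gaussian model.

\begin{lemma}\label{curv}
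If $\beta\le n^{-1/16-\eps}$, then
\be\label{curv2} |\E h^\theta-\E h^{\theta'}|\le R\,|\theta-\theta'| . \ee
\end{lemma}

\begin{proof}
Let $b(i)$ be the partition function from the origin to $(k-1,i)$, and put
\[ D=\log\sum_ib(i)A_k(i+1)-\log\sum_ib(i)A_k(i). \]
The sequence $A_k$ is stationary and independent of $b$, so $\E D=0$. We have
$Q^\theta\{\eta_k=1\}=p(\theta+D)$ and $p(t)=\frac12+\frac t4+O(|t|^3)$. Hence
\[ |\E Q^\theta\{\eta_k=1\}-p(\theta)|\le C(|\theta|^3+\E|D|^3). \]
On $G^\theta$ we have $|D|\le C\beta^2n^\delta$ for $k>\ell$, and
$|D|\le C\beta n^\delta$ for $k\le\ell$. Summing over $k$ gives
\[
\Bigl|\frac d{d\theta}\E h^\theta\Bigr|=|E^\theta X_n-np|
\le Cn^{3\delta}(n\beta^6+\beta^{-1}).
\]
This is at most $R$, because $n\beta^6/R=(n\beta^{16})^{1/3}\le n^{-5\eps}$ and
$\beta^{-1}/R\le\beta$.
\end{proof}

\subsection{An area formula}
We shift a sequence by moving a single deletion across it. For
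$V:\bZ\to[0,\infty)$ let
\[ V^{[j]}(i)=V(i)\quad(i<j),\qquad V^{[j]}(i)=V(i+1)\quad(i\ge j). \]
For $L:\bZ\to[0,\infty)^2$ put $L\cdot V=\sum_iV(i)L(i)\in\bR^2$. One of $L,V$
will always have finite support. Let $\vf\in C^1(\bR)$ satisfy $0\le\vf'\le1$.
Define
\[ I(L,V)=\int\vf(\log z_2)\,d\log z_1 , \]
where the integral runs along the polygonal line with vertices
$L\cdot V^{[j]}$, as $j$ decreases from $+\infty$ to $-\infty$. For a planar set
$\Delta$ put
\[ \mathcal A(\Delta)=\iint_\Delta\frac{\vf'(\log z_2)}{z_1z_2}\,dz_1\,dz_2. \]
We assume that all vertices lie in $(0,\infty)^2$ and that the logarithms of
their coordinates have finite moments. This holds in both applications.

\begin{lemma}\label{area}
{\rm(a)} If $W$ is a positive i.i.d.\ sequence independent of $(L,V)$, then
\[ \E I(L,WV)=\E I(WL,V). \]

{\rm(b)} Let $D_j=\det(L(j-1),L(j))$. Let $\Delta_j$ be the triangle with
vertices $P_j=L\cdot(\Pi V)^{[j]}$, $P_j'=\Pi^*L\cdot V^{[j]}$ and $P_{j+1}'$. Its
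Euclidean area is $\frac{pq}2(V(j+1)-V(j))^2|D_j|$, and
\[ I(L,\Pi V)-I(\Pi^*L,V)=\sum_j\sgn(D_j)\,\mathcal A(\Delta_j). \]
\end{lemma}

\begin{proof}
(a) Condition on $(L,V)$. Moving the deletion from $j+1$ to $j$ changes only the
entry in position $j$. So the corresponding edge in $I(L,WV)$ lies on the line
$t\mapsto N+tL(j)$, where
\[ N=\sum_{i<j}W(i)V(i)L(i)+\sum_{i>j}W(i+1)V(i+1)L(i). \]
Let $\Phi_N(t)$ be the integral of the form along this line from $1$ to $t$.
The edge contributes $\Phi_N(W(j+1)V(j+1))-\Phi_N(W(j)V(j))$.

In $I(WL,V)$ the same edge contributes
$\Phi_{N'}(W(j)V(j+1))-\Phi_{N'}(W(j)V(j))$, where $N'$ has $W(i)$ in place of
$W(i+1)$ in the second sum. The pairs $(N,W(j+1))$, $(N,W(j))$ and $(N',W(j))$
have the same law, so the two means agree.

(b) Put $u_j=V(j+1)-V(j)$. Comparing entries gives
\[
\Pi(V^{[j]})=(\Pi V)^{[j]}+pu_j\ind_{\{j-1\}},\qquad
\Pi(V^{[j+1]})=(\Pi V)^{[j]}-qu_j\ind_{\{j\}}.
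\]
Thus $P_j'=P_j+pu_jL(j-1)$ and $P_{j+1}'=P_j-qu_jL(j)$, which gives the area.
It also shows that $P_j,P_j',P_{j-1}$ are collinear. So $I(L,\Pi V)$ equals the
integral along $\cdots\to P_{j+1}'\to P_j\to P_j'\to\cdots$. Subtracting
$I(\Pi^*L,V)$ leaves the loops $P'_{j+1}\to P_j\to P_j'\to P_{j+1}'$, which have
orientation $-\sgn D_j$. The exterior derivative of the form is
$-\vf'(\log z_2)(z_1z_2)^{-1}dz_1\wedge dz_2$, and Green's theorem finishes the
proof.
\end{proof}

\subsection{Upper bounds}
Theorem \ref{t-rel} is the case $\theta=0$ of the next proposition.

\begin{proposition}\label{p-up}
$\Var h^\theta\le C\beta^2(1+E^\theta|X_n-np|)$.
\end{proposition}

\begin{proof}
Drop $\theta$ from the notation and let $\kappa(x)=\Cov(h(x),h(0))$. Then
$\kappa(x)=0$ for $x>n$. By Lemma \ref{good}(a),
$\kappa(0)-\kappa(1)=\frac12\E(h(1)-h(0))^2\le C\beta^2$.

Fix $1\le x\le n$ and take $\vf(t)=t$. Let $L_0=(\ind_{\{x\}},\ind_{\{0\}})$ and
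$L_k=W_k\Pi^*L_{k-1}$. The components of $L_k$ are the partition functions from
$x$ and from $0$. Put $V_k=A_k/W_k$, so that $V_n\equiv1$ and
$V_{k-1}=\Pi A_k$. Directly from the definition,
\[ I(L_n,V_n)=0,\qquad I(L_0,V_0)=h(0)\bigl(h(x+1)-h(x)\bigr). \]
Lemma \ref{area}(a) gives $\E I(L_k,V_k)=\E I(\Pi^*L_{k-1},A_k)$. Apply Lemma
\ref{area}(b) to $(L_{k-1},A_k)$, and call the resulting triangles and
determinants $\Delta_{k,j}$ and $D_{k,j}$. Summing over $k$ gives
\be\label{cov} |\kappa(x+1)-\kappa(x)|\le\sum_{k,j}\E\mathcal A(\Delta_{k,j}). \ee

Put $(Z_1,Z_2)=(e^{h(x)},e^{h(0)})$. By exchanging paths at their first
intersection, $|D_{k,j}|$ is the total weight of the disjoint pairs from
$\{0,x\}$ to $\{j-1,j\}$ at time $k-1$. So independent polymers from $0$ and $x$
first meet at $(k,j)$ with quenched probability
\[ m_{k,j}=pq\,A_k(j)^2|D_{k,j}|/(Z_1Z_2). \]
On $G$ the ratio of neighboring entries of $A_k$, and hence of $V_{k-1}$, lies
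in $[\frac12,2]$. So every vertex of $\Delta_{k,j}$ has $z_1\ge Z_1/2$ and
$z_2\ge Z_2/2$. It follows that on $G$
\[ \mathcal A(\Delta_{k,j})\le C(\beta^2+\psi_k(j)^2)\,m_{k,j}. \]

Let $m^\circ_{k,j}$ be the value of $m_{k,j}$ when $W_k,\dots,W_{k+J-1}$ are
replaced by $1$. It is independent of $\psi_k(j)$. On $G$ it is within a factor
$\exp(4J\beta n^\delta)\le2$ of $m_{k,j}$. Off $G$ we have
$\mathcal A(\Delta_{k,j})\le C\Gamma^2$. Therefore
\[ \E\mathcal A(\Delta_{k,j})\le C\beta^2\E m^\circ_{k,j}+n^{-40}
\le C\beta^2\E m_{k,j}+2n^{-40}. \]
Only $O(n^2)$ triangles are nondegenerate. So \eqref{cov} is at most $n^{-30}$
plus $C\beta^2$ times the averaged probability that the two polymers meet.

After meeting the polymers are exchangeable. With conditional probability at
least $1/2$, the one from $x$ then ends weakly below the other. Hence the
meeting probability is at most $4P\{|X_n-np|\ge x/2\}$. Now sum over $x$.
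\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{t-lat}]
Let $t=R/n=\beta^2/\sigma$, so that $nt^2=Rt=\sigma$. Let
$s(\theta)=(\Var h^\theta)^{1/2}$. Tilting the reference walk and using
$p'\le1/4$ gives
\[
E^{Q^\theta}e^{\pm t(X_n-np(\theta))}\le\exp\{h^{\theta\pm t}-h^\theta+nt^2/8\}.
\]
By Jensen's inequality and \eqref{curv2},
\be\label{wand}
E^\theta|X_n-np(\theta)|\le\frac{CR}\sigma
\bigl(\sigma+s(\theta-t)+s(\theta)+s(\theta+t)\bigr).
\ee
Put $y_m=1+\max_{|i|\le m}s(it)/\sigma$ and $M=\lfloor2\log n\rfloor$. Since
$\beta^2R=\sigma^2$, Proposition \ref{p-up} and \eqref{wand} give
$y_m\le C\sqrt{y_{m+1}}$ for $m<M$. The bound $|h^\theta|\le\Gamma$ gives
$y_M\le Cn$. By iteration, $y_m\le C$ for $m\le1+\log n$. Thus, for integers
$|i|\le\log n$,
\be\label{ups}
s(it)\le C\sigma,\qquad E^{it}|X_n-np(it)|\le CR.
\ee
The case $i=0$ is the claim.
\end{proof}

\subsection{Lower bounds}
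For $\theta>0$ let $d$ be the quenched mean of $\sgn(X_n^\theta-X_n^0)$, where
$X^\theta$ and $X^0$ are independent samples from $Q^\theta$ and $Q^0$.

\begin{proposition}\label{p-low}
For all $s\ge1$,
\[ \E\bigl[e^{-|h^0-\E h^0|/s}\,d\,\bigr]\le Cs\theta/\beta^2+2n^{-100}. \]
\end{proposition}

\begin{proof}
This time we move the deletion across the forward partition functions. Take
$p=q=1/2$, and label the site $X_k$ by $X_k-k$, so that steps are $0$ or $-1$.
Define
\[
V_0=\ind_{\{0\}},\quad V_k=W_k\Pi V_{k-1},\qquad
L_n(i)=(e^{\theta i},1),\quad L_{k-1}=\Pi^*\tilde L_k,\quad\tilde L_k=W_kL_k .
\]
Then $(Z_1,Z_2)=L_k\cdot V_k$ does not depend on $k$. Its components normalize
$Q^\theta$ and $Q^0$, and $Z_2=e^{h^0}$. By induction, the ratio of the first
component of $L_k(i)$ to the second is nondecreasing in $i$. Hence
\[ D_{k,j}=\det(\tilde L_{k+1}(j-1),\tilde L_{k+1}(j))\le0. \]
Decompose according to the last common site $(k,j)$ of the two paths.
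Intersecting continuations cancel in the determinant, so
\be\label{last}
d=\sum_{k=0}^{n-1}\sum_jm_{k,j},\qquad m_{k,j}=\frac{V_k(j)^2|D_{k,j}|}{4Z_1Z_2}.
\ee
The term $m_{0,0}$ is the difference between the two probabilities of an upward
first step. It is at most the difference of their log-odds, so
$\E m_{0,0}\le\theta$.

Take $\vf(\E h^0)=0$ and $\vf'(u)=e^{-|u-\E h^0|/s}$, so that $|\vf|\le s$. Let
$\Delta_{k,j}$ be the triangles of Lemma \ref{area}(b) for
$(\tilde L_{k+1},V_k)$. Lemma \ref{area}(a) gives
$\E I(L_k,V_k)=\E I(\tilde L_k,\Pi V_{k-1})$. Hence
\be\label{tele}
\sum_{k=1}^{n-1}\sum_j\E\mathcal A(\Delta_{k,j})
=\E I(\tilde L_1,\Pi V_0)-\E I(L_n,V_n).
\ee
We show that the right side is at most $Cs\theta$, and then bound the left side
from below.

\smallskip
\emph{The initial term.} The polygonal line runs from $L_0(0)$ through
$\frac12\tilde L_1(-1)$ to $L_0(-1)$. Its endpoint has the law of
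$(e^{-\theta}Z_1,Z_2)$. Write $d\log z_1=d\log z_2+d\log(z_1/z_2)$. The first
part gives an exact form, whose integral has mean zero. The function
$\log(z_1/z_2)$ is monotone along the line, and its total change has mean
$-\theta$. So $|\E I(\tilde L_1,\Pi V_0)|\le s\theta$.

\smallskip
\emph{The final term.} Put $P_j=L_n\cdot V_n^{[j]}$ and
$M_j=P_j+V_n(j)L_n(j)$. The points $P_{j+1},M_j,P_j$ are collinear, and
$M_{j-1}=P_j+V_n(j)L_n(j-1)$. Along the polygonal line through the $M_j$ we have
$z_2=Z_2$, while $z_1$ goes from $Z_1$ to $e^{-\theta}Z_1$. The integral along
that line is at most $s\theta$ in absolute value.

By Green's theorem, $I(L_n,V_n)$ differs from this integral by at most the sum
of $\mathcal A$ over the triangles $M_jP_jM_{j-1}$. Parametrize such a triangle
by $z=P_j+r(e^{\theta(j-u)},1)$, with $0\le r\le V_n(j)$ and $0\le u\le1$. The
Jacobian is at most $\theta z_1$. So the triangle contributes at most
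\[ \theta\bigl[\vf(h^0)-\vf(h^0+\log(1-\pi_j))\bigr],\qquad\pi_j=V_n(j)/Z_2. \]
This is at most $2\theta\pi_j$ if $\pi_j\le1/2$, and at most $2s\theta$
otherwise. Since $\sum_j\pi_j=1$, we get $|I(L_n,V_n)|\le5s\theta$.

\smallskip
\emph{The triangles.} Let $G_k$ be the event that, in both components, the
ratio of neighboring entries of $\tilde L_{k+1}$ on $[-k-3,2]$ lies in
$[\frac12,2]$. It is independent of $W_1,\dots,W_k$ and contains
$G=G^0\cap G^\theta$.

On $G_k$ each vertex of $\Delta_{k,j}$ is coordinatewise at most $2(Z_1,Z_2)$.
The vertices $L_k\cdot V_k^{[j]}$ and $L_k\cdot V_k^{[j+1]}$ have sum at least
$\frac12(Z_1,Z_2)$, because each entry of $V_k$ survives at least one of the two
deletions. So on a fixed fraction of the triangle, $z_1/Z_1$ and $z_2/Z_2$ lie
in $[\frac18,2]$. This gives
\[
\mathcal A(\Delta_{k,j})\ge c\,\ind_{G_k}\,\vf'(h^0)\,
\frac{(V_k(j+1)-V_k(j))^2|D_{k,j}|}{Z_1Z_2}.
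\]
Condition on all weights except $W=W_k(j)$. As $W$ ranges over $[\frac12,2]$,
the quantities $Z_1$, $Z_2$, $\vf'(h^0)$ and $V_k(j)$ vary by bounded factors.
Moreover $V_k(j)$ is proportional to $W$, and $V_k(j+1)$ does not depend on it.
Since $\inf_a\E[(W-a)^2;\frac12\le W\le2]\ge c\beta^2$, we obtain
\[ \E\mathcal A(\Delta_{k,j})\ge c\beta^2\,\E[\vf'(h^0)m_{k,j};G]. \]
Insert this into \eqref{tele} and use \eqref{last} and $d\le1$.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem \ref{t-lat}]
Take $\theta=i\beta^2/\sigma$ for a large fixed integer $i$. Then
$np(\theta)-n/2\ge iR/5$. By \eqref{ups} and Markov's inequality, the event
$X_n^\theta\le X_n^0$ has averaged probability at most $C/i$. Choose $i$ so that
$\E(1-d)\le1/10$.

Let $s=1+\E|h^0-\E h^0|$. By Jensen's inequality, the left side in Proposition
\ref{p-low} is at least $e^{-1}-1/10$. Hence $s\ge c\sigma$. For large
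$\sigma_0$ this is the lower bound for the free energy. Theorem \ref{t-rel} then
gives $1+E|S_n|\ge c\sigma^2/\beta^2=cR$.
\end{proof}

\subsection{The local estimates}\label{s-loc}
As in \cite{Ra}, we work in time blocks short enough for the disorder to be
weak.

\begin{proof}[Proof of Lemma \ref{good}]
Consider all bridges with endpoints in $[0,5n]\times[-7n,7n]$. There are
polynomially many. Use the notation of Lemma \ref{chaos} with $\zeta=W-1$. For
lengths $m\in\{\ell,3\ell\}$ we have $\beta^2\sqrt m\le Cn^{-\delta/2}$. For the
reference walk of parameter $p$ started at $0$, put
\[ \psi_k(i)=\sum_{r=1}^J\sE\bigl[(\eta_1-p)\,(W_{k-1+r}(i+X_r)-1)\bigr]. \]
The squared coefficients at time $r$ sum to at most $Cr^{-3/2}$. So
$\|\psi_k(i)\|_\nu\le C_\nu\beta$ by \eqref{hyp}.

By Lemma \ref{chaos} and Markov's inequality with a high moment, the following
hold with probability at least $1-n^{-100}$. They define $G^\theta$.
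\begin{itemize}
\item All $|\log W_k(i)|$ and $|\psi_k(i)|$ in this region are at most
$\beta n^\delta$.
\item Every bridge has $U\le n^C$. (This uses only $\E U=1$.)
\item Bridges of length $\ell$ and slope in $[\frac14,\frac34]$ have
$U\ge\frac34$ and $|N_1-N_1^J|\le\beta$.
\item Bridges of length $3\ell$ and slope in $[\frac14,\frac34]$ have
$U\ge\frac34$ and $|N_s|\le\ell^{-1/2}$ for $\ell\le s\le2\ell$.
\end{itemize}

Work on $G^\theta$. Consider a bridge whose length $m$ is a multiple of $\ell$
and whose slope is in $[\frac13,\frac23]$. By Hoeffding's inequality, with
probability at least $1/2$ each of its blocks of length $\ell$ has slope in
$[\frac14,\frac34]$. Hence $U\ge2^{-1-m/\ell}$. Under the polymer measure on this
bridge, the slopes of the two halves differ from that of the whole by more than
$u$ with probability at most
\[ n^C2^{m/\ell}e^{-cu^2m}. \]
This is at most $n^{-10}$ for $u=C\sqrt{(\log n)/\ell}$.

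Start the polymer at $(k-1,i)$ and run it for $n'$ steps, where $n'\in[2n,4n)$
is a power of $2$. Recall that the weights after time $n$ equal $1$. The same
estimate shows that its overall slope is within $u$ of $p$, except with
probability $n^{-10}$. Now bisect repeatedly. With quenched probability at least
$1-n^{-8}$, all its blocks of length $\ell$ have slope within
$Cu\log n\le\beta^2n^\delta$ of $p$.

Given the endpoints of a stretch of slope $v$, its $s$-th step has quenched mean
$v+N_s/U$. Part (b) follows by using three consecutive blocks, with step $k$ in
the middle one.

For (a) use the first block. The first $J$ steps of the bridge and of the
reference walk are at total variation distance at most
$C(J|v-p|+J^2/\ell)\le C\beta^2n^{3\delta}$. Hence
$|N_1^J-\psi_k(i)|\le\beta$. So the first step has quenched mean within
$C(\beta+|\psi_k(i)|)$ of $p$. This mean equals
$pA_k(i+1)/(qA_k(i)+pA_k(i+1))$, and (a) follows.
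\end{proof}

\section{Facts about Brownian and Bernoulli bridges}\label{facts}

\begin{lemma}
Let $V$ be a Brownian bridge of variance $2$ in $\bR^d$, $d\le3$, on $[0,t_0]$
with $t_0\ge3$. Reweight its law by a function of its values at a set of times
spaced one unit apart. Assume that changing one value changes the logarithm of
the weight by at most $7\beta^2$. Let $O_t$ be the largest distance between $V$
and its chord over $[0,t]$. Then for $1\le t\le t_0$,
\be\label{chord} \mathrm{Prob}\{O_t>u\}\le6\exp\{14\beta^2t-u^2/(3t)\}. \ee
Moreover, with probability at least $1/2$,
\be\label{descent}
\sup_{t\le3}\Bigl|V_t-V_0-\frac t{t_0}(V_{t_0}-V_0)\Bigr|\le C(1+\beta\log t_0).
\ee
\end{lemma}

\begin{proof}
Given $V$ outside $(0,t)$, the density with respect to a bridge is at most
$e^{14\beta^2t}$. The reflection principle in each coordinate gives
\eqref{chord}.

Let $t_i=2^{-i}t_0$, and stop at the last index with $t_i\ge3$. For large $C$,
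\eqref{chord} and a union bound show that with probability at least $1/2$ we
have $O_{t_i}\le C(\beta t_i+t_i^{3/4})$ for all $i$. The slopes of the chords
over $[0,t_i]$ and $[0,t_{i+1}]$ then differ by at most
$2C(\beta+t_i^{-1/4})$. Sum over $i$ and use the bound on the last $O_{t_i}$.
\end{proof}

We use the following inequality of Rio \cite{Ri}. If $\nu\ge2$ and
$\E[Y\,|\,X]=0$, then $\|X+Y\|_\nu^2\le\|X\|_\nu^2+(\nu-1)\|Y\|_\nu^2$. Let
$\zeta_a$ be independent and centered, with $\|\zeta_a\|_\nu\le C_\nu\beta$.
Induction on the number of variables gives
\be\label{hyp}
\Bigl\|\sum_Sc_S\prod_{a\in S}\zeta_a\Bigr\|_\nu^2\le\sum_Sc_S^2\,(C_\nu'\beta^2)^{|S|}.
\ee

Index such variables by lattice sites. Let $\sE$ be the uniform law on paths
with $m$ steps $\eta_r\in\{0,1\}$ and fixed endpoints, and let $v$ be the slope.
Put
\[
U=\sE\prod_{r=1}^{m-1}(1+\zeta_{r,X_r}),\qquad
N_s=\sE\Bigl[(\eta_s-v)\prod_{r=1}^{m-1}(1+\zeta_{r,X_r})\Bigr].
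\]
Let $N_1^J$ be the part of $N_1$ that is linear in $\zeta$ and involves only
times $r\le J$. We estimate these variables by the chaos expansion, as in
\cite{AKQ}.

\begin{lemma}\label{chaos}
Let $v\in[\frac14,\frac34]$ and $\nu\ge2$. Suppose $\lambda=\beta^2\sqrt m$ is
small enough, depending on $\nu$. Then for $m/3\le s\le2m/3$,
\[
\|U-1\|_\nu^2\le C_\nu\lambda,\qquad\|N_s\|_\nu^2\le C_\nu\lambda/m,\qquad
\|N_1-N_1^J\|_\nu^2\le C_\nu\beta^2(\lambda+J^{-1/2}).
\]
\end{lemma}

\begin{proof}
None of the three variables has a constant term. A monomial of degree $r$ cuts
$[0,m]$ into gaps of lengths $t_0,\dots,t_r$. View the bridge as a conditioned
walk of parameter $v$. The coefficient in $U$ is then a product of binomial
kernels $f_{t_i}$, divided by $f_m(vm)\ge cm^{-1/2}$. These kernels satisfy
$\sum_zf_t(z)^2\le Ct^{-1/2}$ and $\sup_zf_t(z)^2\le Ct^{-1}$.

In $N_s$ the gap containing step $s$, of length $t_*$ say, has instead the
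kernel $v(1-v)(f_{t_*-1}(z-1)-f_{t_*-1}(z))$. For this kernel both bounds gain a
factor $t_*^{-1}$. Use the supremum on the longest gap and sum over the other
spatial increments. For given times, the squared coefficients then sum to at
most $C^r\sqrt m\prod_it_i^{-1/2}$, with an extra factor $t_*^{-1}$ for $N_s$.

Put $w(0)=1$ and $w(a)=(ma)^{-1/2}$ for $a\ge1$. The sum of
$\prod_it_i^{-1/2}$ over $j$ gaps of total length $a\le m$ is at most
$(C\sqrt m)^jw(a)$. So the squared coefficients of degree $r$ in $U$ sum to at
most $(C\sqrt m)^r$. For $N_s$ this bound is multiplied by
\[ \sqrt m\sum_{0\le a<s\le b\le m}w(a)\,(b-a)^{-3/2}\,w(m-b). \]
If $m/3\le s\le2m/3$, this factor is at most $C/m$, because
$(b-a)^{-3/2}\le(s-a)^{-3/4}(b-s+1)^{-3/4}$. If $s=1$, it is at most
$Cm^{-1/2}$, and the terms with $b>J$ contribute at most $C(mJ)^{-1/2}$. Now
apply \eqref{hyp} and sum over $r$.
\end{proof}

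\begin{thebibliography}{99}

\bibitem{AKQ0} T.~Alberts, K.~Khanin and J.~Quastel, \emph{Intermediate
disorder regime for directed polymers in dimension $1+1$}, Phys. Rev. Lett.
\textbf{105} (2010), 090603.

\bibitem{AKQ} T.~Alberts, K.~Khanin and J.~Quastel, \emph{The intermediate
disorder regime for directed polymers in dimension $1+1$}, Ann. Probab.
\textbf{42} (2014).

\bibitem{AB} S.~Armstrong and A.~Bou-Rabee, \emph{Fluctuation bounds for
rotationally invariant first-passage percolation}, arXiv:2610.42124.

\bibitem{BSS} R.~Basu, V.~Sidoravicius and A.~Sly, \emph{Rotationally invariant
first passage percolation: breaking the $n/\log n$ variance barrier},
arXiv:2604.01214.

\bibitem{GQ} Y.~Gu and J.~Quastel, \emph{Integration by parts and invariant
measure for KPZ}, arXiv:2409.08465.

\bibitem{GQX} Y.~Gu, J.~Quastel and T.~Xian, \emph{Height function covariance
and point-to-line coalescence in the directed landscape}, arXiv:2611.33444.

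\bibitem{KM} S.~Karlin and J.~McGregor, \emph{Coincidence probabilities},
Pacific J. Math. \textbf{9} (1959).

\bibitem{KQ} A.~Krishnan and J.~Quastel, \emph{Tracy-Widom fluctuations for
perturbations of the log-gamma polymer in intermediate disorder},
arXiv:1610.06975.

\bibitem{LS} B.~Landon and P.~Sosoe, \emph{Tail bounds for the O'Connell-Yor
polymer}, arXiv:2209.12704.

\bibitem{Me} O.~Mejane, \emph{Upper bound of a volume exponent for directed
polymers in a random environment}, Ann. Inst. H. Poincar\'e Probab. Statist.
\textbf{40} (2004), 299--308.

\bibitem{MSV} G.~R.~Moreno Flores, T.~Sepp\"al\"ainen and B.~Valk\'o,
\emph{Fluctuation exponents for directed polymers in the intermediate disorder
regime}, arXiv:1312.0519.

\bibitem{NP} C.~M.~Newman and M.~S.~T.~Piza, \emph{Divergence of shape
fluctuations in two dimensions}, Ann. Probab. \textbf{23} (1995).

\bibitem{NV} I.~Nourdin and F.~Viens, \emph{Density formula and concentration
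inequalities with Malliavin calculus}, Electron. J. Probab. \textbf{14} (2009).

\bibitem{Pe} M.~Petermann, \emph{Superdiffusivity of directed polymers in
random environment}, Ph.D. thesis, Universit\"at Z\"urich, 2000.

\bibitem{Ra} J.~Ransford, \emph{Universality of directed polymers in the
intermediate disorder regime}, arXiv:2304.04871.

\bibitem{RSZZ} F.~Rassoul-Agha, X.~Shen, R.~Zhang and G.~Zheng,
\emph{Coalescence and fluctuations of O'Connell--Yor polymers via the
free-energy correlation profile}, arXiv:2609.02064.

\bibitem{Ri} E.~Rio, \emph{Moment inequalities for sums of dependent random
variables under projective conditions}, J. Theoret. Probab. \textbf{22} (2009).

\end{thebibliography}

\end{document}
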